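\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbf C}
\newcommand{\LL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Entire minimal graphs and minimizing cones]{Existence of entire minimal graphs asymptotic to\\ an arbitrary strictly minimizing regular cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 35J93, 49Q05}
\keywords{Minimal surface equation, Bernstein problem, area-minimizing cones, radial graphs}

\begin{abstract}
Every blow-down of a non-affine entire minimal graph is a cylinder $C\times\R$ over a singular area-minimizing hypercone $C$. We study the converse problem and show that, if $C$ is strictly minimizing and has an isolated singularity, then $C\times\R$ is the unique blow-down of an entire minimal graph. No symmetry, no condition on the spectrum of the link and no strict stability are required. The proof combines a maximum principle, based on the positive support function of a minimal radial graph, with a degree argument.
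\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the behaviour at infinity of entire solutions $u\colon\R^n\to\R$ of the minimal surface equation
\begin{equation}\label{mse}
\operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=0 .
\end{equation}
By the work of Fleming and De Giorgi (see \cite[Chapter 17]{Gi}), if $u$ is not affine then every blow-down of its graph is a cylinder $C\times\R$, where $C\subset\R^n$ is a singular area-minimizing hypercone. Such cones exist only for $n\ge8$. We are interested in the converse question: \emph{given $C$, is there an entire solution whose graph has $C\times\R$ as its blow-down?}

Let us fix the terminology. An area-minimizing hypercone $C=\partial E$ is \emph{regular} if its singular set is $\{0\}$. Following Hardt and Simon \cite{HS}, it is \emph{strictly minimizing} if there is $\Theta>0$ such that, for all small $\epsilon>0$, every integral current which has the same boundary as $C\cap B_1$ and avoids $B_\epsilon$ has mass at least $\mathcal H^{n-1}(C\cap B_1)+\Theta\epsilon^{n-1}$. All the regular minimizing hypercones known to us have this property. Our main result is the following.

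\begin{theorem}\label{thm:main}
Let $C=\partial E\subset\R^n$ be a regular, strictly minimizing hypercone. Then there exists a solution $u\in C^\infty(\R^n)$ of \eqref{mse} such that
\begin{equation}\label{blowdown}
\lim_{\theta\to\infty}\frac{u(\theta x)}{\theta}=
\begin{cases}+\infty&\text{if }x\in E,\\ -\infty&\text{if }x\notin\overline E.\end{cases}
\end{equation}
In particular $C\times\R$, with multiplicity one, is the unique blow-down of the graph of $u$.
\end{theorem}

By adding idle variables, the same conclusion holds for the cones $C\times\R^l$.

We can also locate the graph more precisely. By \cite{HS}, the two sides of $C$ are foliated by the dilations of two smooth minimal radial graphs $S_+$ and $S_-$. Set $t=\pm\theta$ on $\theta S_\pm$ and $t=0$ on $C$. Let $-\gamma<0$ be the larger of the homogeneities of the positive homogeneous Jacobi fields of $C$.

\begin{theorem}\label{thm:asymp}
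Let $0<q_-<\frac1{1+\gamma}<q_+$. The solution in Theorem \ref{thm:main} can be chosen so that, for some $c>0$:
\begin{itemize}
\item[(i)] $|t(x)|\le(1+|x|+|u(x)|)^{q_+}$ for every $x\in\R^n$;
\item[(ii)] $|u(x)|\le|x|$ whenever $|x|\ge1$ and $|t(x)|\le c|x|^{q_-}$.
\end{itemize}
\end{theorem}

The first answer to the question above is due to Bombieri, De Giorgi and Giusti \cite{BDG}, who treated the Simons cones by means of explicit barriers. Simon \cite{Si89} obtained entire solutions for a large class of isoparametric cones. He also analysed the behaviour at infinity of solutions asymptotic to a cylinder over a regular strictly minimizing cone. Mooney and Yang \cite{MY} built entire graphs for anisotropic integrands, again starting from cones with large symmetry groups. These constructions use more information on the cone than its minimizing property. To our knowledge, no existence theorem under strict minimality alone was available. We point out that our results do not cover general cones with non-isolated singularities, nor regular cones which are not strictly minimizing, if there are any. For those the question remains open. For recent work on strict minimality we refer to \cite{Niu}.

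Let us explain what is difficult about a general cone. As in \cite{Si89}, one expects the graph to be described at large scales by the Jacobi field $z|x|^{-\gamma}\phi_1$ of $C\times\R$, where $z$ is the vertical variable and $\phi_1$ is the first eigenfunction of the link. The natural plan is to solve Dirichlet problems with steep data and to blow up near the origin. However, any Jacobi field of $C$ of homogeneity less than $1-\gamma$ prevails over $z|x|^{-\gamma}\phi_1$ at small scales, and the limit may then be a vertical cylinder. Fields of homogeneity exactly $1-\gamma$ produce a resonance. Finally, the limit could take the values $\pm\infty$ on large sets. In the absence of symmetries none of these phenomena is excluded a priori.

Our strategy has points in common with the work of Caldiroli and Iacopetti \cite{CI} on $H$-surfaces in cones. They observe that in a dilation invariant geometry the relevant quantity is the support function, that is, the normal component of the position vector. They control its sign by the maximum principle and draw a global conclusion from degree theory. We use the same two tools for a different purpose. The positive support function of the radial graphs $S_\pm$ is the weight in a maximum principle which controls a minimal graph near the singular axis of $C\times\R$. The Brouwer degree then selects boundary data for which the dangerous Jacobi fields vanish at the blow-up scale.

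The use of the Hardt--Simon leaves as barriers near the axis of a cylindrical cone is due to Simon \cite{Si21}, Sz\'ekelyhidi \cite{Sz}, and Edelen and Sz\'ekelyhidi \cite{ES}. The version given here does not need strict stability. The removal of finitely many modes by a topological argument is familiar from the construction of singularities of geometric flows, see \cite{Ve}.

The paper is organized as follows. Sect.~2 collects notation and known facts. Sect.~3 is devoted to the maximum principle. In Sect.~4 we introduce a family of Dirichlet problems, and in Sect.~5 we linearize their solutions. Sect.~6 contains the degree argument and the proofs of Theorems \ref{thm:main} and \ref{thm:asymp}.

\section{Notation and preliminary results}

From now on $C=\partial E$ is as in Theorem \ref{thm:main}, with $E$ open. We set $k=n-1$ and $\Sigma=C\cap\mathbb S^{n-1}$, which is connected. We denote by $\nu$ the unit normal of $C$ pointing into $E$, and by $B$ the open unit ball of $\R^n$. Points of $\R^{n+1}$ are written $X=(x,z)$, and $r=|x|$. Points of $\CC:=(C\setminus\{0\})\times\R$ are also written $(r\omega,z)$ with $\omega\in\Sigma$. The symbols $\lesssim$ and $\simeq$ denote inequalities up to constants depending only on $C$ and $q_\pm$.

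For $y\in C\setminus\{0\}$ and $|\sigma|\le\sigma_0|y|$ we set
$$\Xi(y,\sigma):=\frac{y+\sigma\nu(y)}{\sqrt{1+\sigma^2/|y|^2}} .$$
If $\sigma_0$ is small, these are coordinates in a conical neighbourhood of $C\setminus\{0\}$, and $|\Xi(y,\sigma)|=|y|$. We call \emph{arcs} the curves $\sigma\mapsto\Xi(y,\sigma)$. The \emph{graph over $\CC$} of a function $w$ is the set of points $(\Xi(y,w(y,z)),z)$. Put $[w]:=r^{-1}|w|+|\nabla w|+r|\nabla^2w|$. If $[w]$ is small and the graph is minimal, then
\begin{equation}\label{eqw}
\LL w=Q,\qquad |Q|\lesssim r^{-1}[w]^2,\qquad
\LL:=\partial_r^2+\frac{k-1}{r}\partial_r+\frac{\Delta_\Sigma+|A_\Sigma|^2}{r^2}+\partial_z^2 .
\end{equation}
This can also be regarded as a homogeneous linear equation for $w$ with coefficients close to those of $\LL$, so that Schauder estimates apply.

Let $\mu_1<\mu_2\le\dots$ be the eigenvalues of $-\Delta_\Sigma-|A_\Sigma|^2$, with orthonormal eigenfunctions $\phi_j$ and $\phi_1>0$. Since $C$ is stable, the polynomial $P_j(s):=s(s+k-2)-\mu_j$ has real roots $\gamma_j^-\le\gamma_j^+$. Since $\mu_1<0$, the number $\gamma:=-\gamma_1^+$ satisfies $0<\gamma\le(k-2)/2$. If $w_j:=\int_\Sigma w\phi_j\,d\omega$, then $\int_\Sigma(\LL w)\phi_j\,d\omega=\LL_jw_j$, where
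$$\LL_j:=\partial_r^2+\frac{k-1}{r}\partial_r-\frac{\mu_j}{r^2}+\partial_z^2 .$$
We introduce the finite sets
$$J:=\{j:\gamma_j^+<1-\gamma\},\qquad J_0:=\{j:\gamma_j^+=1-\gamma\},$$
and we notice that $1\in J$.

Theorem \ref{thm:asymp} becomes stronger as $q_\pm$ approach $1/(1+\gamma)$. Thus, setting $d_\pm:=(1+\gamma)q_\pm$, we may assume that
\begin{equation}\label{choiceq}
d_+<2,\qquad \Big(\gamma+\frac32\Big)q_+<\frac32,\qquad
\gamma+\gamma_j^+,\ 1+\gamma+\gamma_j^+\notin[d_-,d_+]\setminus\{1\}\quad\forall j .
\end{equation}
In particular $q_+<1$.

\begin{theorem}[see Theorems 2.1 and 3.2 in \cite{HS}]\label{thm:HS}
There exist smooth, properly embedded, area-minimizing hypersurfaces $S_+\subset E$ and $S_-\subset\R^n\setminus\overline E$ such that each ray from the origin contained in either side of $C$ meets $S_+\cup S_-$ exactly once, and transversally. Outside a compact set, $S_\pm$ is the graph over $C$ of a function $w_\pm$. Since $C$ is strictly minimizing, after suitable dilations of $S_\pm$ we have
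$$w_\pm=\pm g(r)\,\phi_1\,(1+o(1))\quad\text{as }r\to\infty,$$
where $g(r)=r^{-\gamma}$ if $\gamma_1^-<\gamma_1^+$, and $g(r)=r^{-\gamma}\log r$ if $\gamma_1^-=\gamma_1^+$.
\end{theorem}

The function $t$ defined in the Introduction is continuous, $1$-homogeneous and smooth off $C$. The sets $\{t>t_0\}$ minimize perimeter. After reducing $\sigma_0$, each leaf meets each arc at most once, so $t$ is increasing along the arcs. For $s>0$ we set $h(s):=s^{1+\gamma}$ in the first case of Theorem \ref{thm:HS}, and $h(s):=s^{1+\gamma}\log(e+1/s)$ in the second one; we also set $h(0):=0$. Then $h$ is increasing and
\begin{gather}
\dist(x,C)\simeq|x|\,h\big(|t(x)|/|x|\big)\quad\forall x\neq0,\label{dist}\\
\frac{\theta^{1+\gamma}}{1+\log\theta}\,h(s)\le h(\theta s)\le\theta^{1+\gamma}h(s)\quad\forall\theta\ge1,\qquad
\lim_{s\to0}\frac{h(\theta s)}{h(s)}=\theta^{1+\gamma}\quad\forall\theta>0 .\label{hprop}
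\end{gather}
In particular $h(s)\lesssim h(s')$ implies $s\lesssim s'$.

We shall need two further classical results.

\begin{theorem}[see \cite{Mi} and Chapter 16 in \cite{Gi}]\label{thm:Mir}
Any sequence of solutions of \eqref{mse} on balls exhausting $\R^n$ has a subsequence converging a.e.\ to some $u\colon\R^n\to[-\infty,+\infty]$. The sets $\{u=+\infty\}$ and $\{u=-\infty\}$ minimize perimeter in $\R^n$. If both are negligible, then $u$ agrees a.e.\ with a smooth entire solution of \eqref{mse}.
\end{theorem}

\begin{theorem}[see \cite{Si87} and \cite{BG}]\label{thm:SMP}
If $F_1\subset F_2$ minimize perimeter in $\R^n$ and their boundaries have a common point, then $F_1=F_2$.
\end{theorem}

We conclude with a Liouville property for Jacobi fields.

\begin{proposition}\label{prop:jacobi}
Let $\ell\in(0,\infty]$ and let $v$ solve $\LL v=0$ in $\CC\cap\{r<\ell\}$, with $|v|\le c\,r^{-\gamma}(1+|X|)^{d_+}$ for some $c$. If $\ell<\infty$, assume that $v$ is continuous up to $\{r=\ell\}$, where it equals a linear combination of $z\phi_1$ and of the $\phi_j$ with $j\in J$. Then there are constants $A$ and $c_j$ such that
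\begin{equation}\label{expansion}
v=A\,z\,r^{-\gamma}\phi_1+\sum_{j\in J\cup J_0}c_j\,r^{\gamma_j^+}\phi_j .
\end{equation}
\end{proposition}

\begin{proof}
If $\ell<\infty$ we subtract a function of the form \eqref{expansion}, and so we may assume that $v=0$ on $\{r=\ell\}$.

Fix $j$ and take the Fourier transform of $v_j$ in $z$, in the sense of tempered distributions. On $\{\xi\neq0\}$ the equation $\LL_jv_j=0$ gives
$$\widehat{v_j}(r,\xi)=r^{-(k-2)/2}\big(\alpha_1(\xi)I_m(|\xi|r)+\alpha_2(\xi)K_m(|\xi|r)\big),\qquad m=\tfrac12(\gamma_j^+-\gamma_j^-),$$
where $\alpha_1,\alpha_2$ are distributions and $I_m,K_m$ are the modified Bessel functions. As $r\to0$, the function $r^{-(k-2)/2}K_m(|\xi|r)$ behaves like $r^{\gamma_j^-}$ if $m>0$, and like $r^{-\gamma}|\log r|$ if $m=0$. In both cases it is much larger than $r^{-\gamma}$. Dividing by it and letting $r\to0$ we find $\alpha_2=0$. Then $\alpha_1=0$, by the boundary condition if $\ell<\infty$, and by the exponential growth of $I_m$ if $\ell=\infty$.

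Hence $v_j$ is a polynomial in $z$, of degree at most one because $d_+<2$. Its coefficients solve the radial equation and are $O(r^{-\gamma})$ near $0$, so they are multiples of $r^{\gamma_j^+}$. If $\ell<\infty$ they vanish. If $\ell=\infty$, the growth bound and \eqref{choiceq} leave only the terms in \eqref{expansion}.
\end{proof}

\section{The support function of the leaves and a maximum principle}

We work on the side $E$, the other side being analogous. Let $\nu_S:=\nabla t/|\nabla t|$ be the unit normal of the leaves, and let
$$p:=x\cdot\nu_S=t/|\nabla t|>0$$
be their support function. It is $1$-homogeneous and $p\le r$. We denote by $\nabla^S$ and $\Delta_S$ the gradient and the Laplacian along the leaves, and we set
$$\Delta_p:=\Delta_S+2\nabla^S\log p\cdot\nabla^S .$$

By Theorem \ref{thm:HS} and Schauder estimates, $w_+(R\,\cdot)/g(R)\to r^{-\gamma}\phi_1$ smoothly on compact subsets of $C\setminus\{0\}$ as $R\to\infty$. On $S_+$ the function $p$ is the normal velocity of the family $\theta S_+$ at $\theta=1$, so it equals $w_+-r\partial_rw_+$ to leading order. Therefore $p(R\,\cdot)/g(R)\to(1+\gamma)r^{-\gamma}\phi_1$ smoothly. It follows that
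\begin{equation}\label{leaf}
|A_S|+|\nabla^S\log p|\lesssim r^{-1}\ \text{ in }E,\qquad x\cdot\nabla^S\log p\to-\gamma\ \text{ as }x\to\infty\text{ on }S_+ .
\end{equation}

\begin{proposition}\label{prop:eta}
There is a smooth $2$-homogeneous function $\eta$ on $E$ such that $\Delta_p\eta\ge1$ and $r^{-2}|\eta|+r^{-1}|\nabla\eta|+|D^2\eta|\lesssim1$.
\end{proposition}

\begin{proof}
On $S_+$ we have $\Delta_pr^2=2k+4x\cdot\nabla^S\log p\to2k-4\gamma\ge4$ at infinity. Choose $R_0$ such that $\Delta_pr^2\ge2$ on $S_+\cap\{r\ge R_0\}$. Let $\zeta$ solve $\Delta_p\zeta=2$ in a bounded domain of $S_+$ containing $S_+\cap\{r\le3R_0\}$.

For $\Lambda\ge1$ large, the function $\Lambda(r^2-4R_0^2)$ is less than $\zeta-1$ where $r\le R_0$, and greater than $\zeta+1$ near $\{r=3R_0\}$. A regularized maximum of these two functions gives $\eta_0\in C^\infty(S_+)$ with $\Delta_p\eta_0\ge2$ and $\eta_0=\Lambda(r^2-4R_0^2)$ for $r\ge3R_0$.

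Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. By \eqref{leaf}, $|\Delta_p\chi(r/R_1)|\lesssim R_1^{-2}$. Hence for $R_1$ large the function $\eta:=\eta_0+4\Lambda R_0^2\chi(r/R_1)$ satisfies $\Delta_p\eta\ge1$, and it equals $\Lambda r^2$ outside a compact subset of $S_+$. Its $2$-homogeneous extension to $E$ equals $\Lambda r^2$ in a conical neighbourhood of $C$, and so it has all the required properties.
\end{proof}

The next result says that, inside a thin cylinder, a minimal graph cannot be much farther from $C\times\R$, as measured by $t$, than it is on the lateral boundary.

\begin{proposition}\label{prop:tube}
There is $c_0\in(0,1)$ with the following property. Let $0<r_0\le c_0T$, and let $M$ be the graph of a function which is continuous on $\{r\le r_0\}$ and solves \eqref{mse} in $\{r<r_0\}$. Let $(x_0,z_0)\in M$ be such that $t(x_0)\neq0$ and
$$|t|\le3|t(x_0)|\quad\text{on }M\cap\{|z-z_0|\le T\}.$$
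Then there is $(x',z')\in M$ with $|x'|=r_0$, $|z'-z_0|\le T$ and $|t(x')|\ge|t(x_0)|/3$.
\end{proposition}

\begin{proof}
We may assume that $T=1$, $z_0=0$ and $t(x_0)>0$. We set
$$\tau:=\log t,\qquad f:=K\eta-3z^2,\qquad\Psi:=\tau+f .$$
The constant $K$ will be chosen large and then $c_0$ small. In particular we require that $|K\eta|\le1/2$ and $|\nabla f|\le7$ for $r\le c_0$ and $|z|\le1$.

The function $\Psi$ attains its maximum on $M\cap\{t>0,\ |z|\le1\}$, because it tends to $-\infty$ as $t\to0$. The maximum is at least $\tau(x_0)-\frac12$. It is not attained on $\{|z|=1\}$, where $\Psi\le\tau(x_0)+\log3+\frac12-3$. If it is attained at a point $(x',z')$ with $|x'|=r_0$, then $\tau(x')\ge\tau(x_0)-1$ and we are done.

Assume by contradiction that the maximum is attained at an interior point. There $\nabla\Psi$ is normal to $M$ and, since $M$ is minimal, $\tr_{TM}D^2\Psi=\Delta_M\Psi\le0$. Let $\Pi\subset\R^{n+1}$ be the hyperplane orthogonal to $(\nu_S,0)$, and let $\nabla'$ be the component of the gradient along $\Pi$. Since $\nabla\tau=\nu_S/p$, the normal of $M$ is parallel to $\nu_S+\xi$, where
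$$\xi:=\frac{p\,\nabla'f}{1+p\,\partial_{\nu_S}f},\qquad|\xi|\lesssim p\le c_0 .$$
For every symmetric bilinear form $\mathcal B$ we have
\begin{equation}\label{trace}
\tr_{TM}\mathcal B=\tr_\Pi\mathcal B+\frac{|\xi|^2\mathcal B(\nu_S,\nu_S)-2\mathcal B(\nu_S,\xi)-\mathcal B(\xi,\xi)}{1+|\xi|^2}.
\end{equation}

Take first $\mathcal B=D^2\tau$. The leaves are minimal, so $\tr_\Pi\mathcal B=0$, and $|\mathcal B(\xi,\xi)|\lesssim|\xi|^2/(rp)\lesssim1$ by \eqref{leaf}. Moreover $\mathcal B(\nu_S,\cdot)=\nabla(1/p)$. Euler's identity for the $(-1)$-homogeneous function $1/p$ reads
$$p\,\partial_{\nu_S}(1/p)=-1/p-x\cdot\nabla^S(1/p).$$
Together with \eqref{leaf}, this gives $|\mathcal B(\nu_S,\nu_S)|\lesssim p^{-2}$. Since $p$ does not depend on $z$, we obtain
$$\tr_{TM}D^2\tau=2K\,\nabla^S\eta\cdot\nabla^S\log p+O(1)+O(Kc_0),$$
where the implied constants do not depend on $K$ or $c_0$.

Taking $\mathcal B=D^2f$ in \eqref{trace}, and using again the minimality of the leaves, we get $\tr_{TM}D^2f=K\Delta_S\eta+O(1)+O(Kc_0)$. Summing up,
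$$0\ge\Delta_M\Psi=K\Delta_p\eta+O(1)+O(Kc_0).$$
Since $\Delta_p\eta\ge1$, this is false for $K$ large and $c_0$ small.
\end{proof}

\section{A family of Dirichlet problems}

We fix $a_0,c_1>0$ such that $c_1\phi_1+|\sum_{j\in J}a_j\phi_j|<\sigma_0$ for all $a\in\R^J$ with $|a|\le a_0$. For such $a$ and for $\kappa>0$ we define $\varphi\in C^0(\partial B)$ as follows. At the points $\Xi(\omega,\sigma)$, it is the truncation at the levels $\pm c_1/\kappa$ of
$$\frac{\sigma-\sum_{j\in J}a_j\phi_j(\omega)}{\kappa\,\phi_1(\omega)} .$$
At the remaining points it equals $c_1/\kappa$ in $E$ and $-c_1/\kappa$ outside $E$. Thus, in the slab $\{|z|<c_1/\kappa\}$, the graph of $\varphi$ is the graph over $\CC\cap\{r=1\}$ of the function
\begin{equation}\label{bdata}
\kappa z\phi_1+\sum_{j\in J}a_j\phi_j .
\end{equation}

Let $u_{\kappa,a}\in C^\infty(B)\cap C^0(\overline B)$ be the solution of \eqref{mse} with boundary values $\varphi$ (see \cite[Chapter 16]{GT}). By the comparison principle it is unique and depends continuously on $a$ in the uniform norm. Its graph $M=M_{\kappa,a}$ over $\overline B$ is compact and area-minimizing. We begin with a global bound.

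\begin{proposition}\label{prop:global}
Let $q_0:=\frac12\big(\frac1{1+\gamma}+q_+\big)$ and $m:=\max_M|t|\,(c_0^{-1}+|z|)^{-q_0}$. Then $h(m)\lesssim\kappa+|a|$.
\end{proposition}

\begin{proof}
Let the maximum be attained at $(x_0,z_0)$ and set $T:=c_0^{-1}+|z_0|$. On $M\cap\{|z-z_0|\le T\}$ we have $|t|\le m(2T)^{q_0}\le2|t(x_0)|$. Proposition \ref{prop:tube} with $r_0=1$ yields $x'\in\partial B$ with $|\varphi(x')|\le2T$ and $|t(x')|\ge mT^{q_0}/3$.

By the definition of $\varphi$ we have $\dist(x',C)\lesssim\kappa|\varphi(x')|+|a|$. Since $(1+\gamma)q_0>1$, from \eqref{dist} and \eqref{hprop} we infer that
$$Th(m)\lesssim h(mT^{q_0}/3)\lesssim T(\kappa+|a|).\qedhere$$
\end{proof}

We measure the distance of $M$ from $C\times\R$ by means of a family of weights. For $0<\rho\le R\le1$ we set
$$W_{\rho,R}(s):=\begin{cases}R(\rho/R)^{q_-}&\text{if }0\le s\le\rho,\\ R(s/R)^{q_-}&\text{if }\rho\le s\le R,\\ R(s/R)^{q_+}&\text{if }s\ge R,\end{cases}
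\qquad\|M\|_{\rho,R}:=\max_{(x,z)\in M}\frac{|t(x)|}{W_{\rho,R}(|(x,z)|)}>0 .$$
The weight $W_{\rho,R}$ is nondecreasing, and $W_{\rho,R}(\theta s)\le\theta W_{\rho,R}(s)$ for $\theta\ge1$. One checks directly that $W_{\rho,\rho}\le W_{\rho,R}\le(R/\rho)^{1-q_-}W_{\rho,\rho}$. Hence
\begin{equation}\label{compare}
(\rho/R)^{1-q_-}\|M\|_{\rho,\rho}\le\|M\|_{\rho,R}\le\|M\|_{\rho,\rho}.
\end{equation}

\begin{proposition}\label{prop:graph}
There is $\varepsilon_0\in(0,1)$ with the following property. Let $u=u_{\kappa,a}$, let $0<\rho\le R\le1$, and set $\lambda:=\|M\|_{\rho,R}W_{\rho,R}$.
\begin{itemize}
\item[(i)] If $x\in\overline B$, $z\in\R$ and $\pm t(x)>\lambda(|(x,z)|)$, then $\pm u(x)>|z|$.
\item[(ii)] In the region $G:=\{X:0<r\le1,\ \lambda(|X|)\le\varepsilon_0r\}$, the hypersurface $M$ is the graph over $\CC\cap G$ of a smooth function $w$. It equals \eqref{bdata} on $\{r=1\}$, and
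\begin{equation}\label{estw}
[w]+r^2|\nabla^3w|\lesssim h\big(\lambda(|X|)/r\big).
\end{equation}
Along each arc, $u(\Xi(y,\sigma))-z$ has the sign of $\sigma-w(y,z)$. In particular $w$ is increasing in $z$.
\item[(iii)] If $\lambda(2)\le\varepsilon_0$, then $\kappa+|a|\lesssim h(\lambda(1))$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We consider the upper sign. Since $|t(x)|\le\lambda(|(x,u(x))|)$ and $\lambda$ is nondecreasing, we have $|u(x)|>|z|$. For $1\le\theta\le1/|x|$ we have $t(\theta x)>\theta\lambda(|x|)\ge\lambda(\theta|x|)$, so $u(\theta x)\neq0$. Hence $u(x)$ has the sign of $\varphi(\hat x)$, where $\hat x:=x/|x|$ satisfies $t(\hat x)>\lambda(1)$.

If $\hat x$ lies on no arc, then $\varphi(\hat x)>0$ by definition. Otherwise $|t|\le\lambda(1)$ at the zero of $\varphi$ on the arc of $\hat x$. Since $t$ is increasing along the arc, we find again $\varphi(\hat x)>0$.

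(ii) Let $X_0=(x_0,z_0)\in G$ and $r_0:=|x_0|$. In the box $\{r_0/2\le r\le2r_0,\ |z-z_0|\le r_0\}$ we have $\lambda(|X|)\le3\lambda(|X_0|)\le3\varepsilon_0r_0$. By (i), the subgraph of $u$ differs there from $E\times\R$ only inside $\{|t|\le3\varepsilon_0r_0\}$.

Suppose that the box meets $\{r=1\}$. Then (i), applied at a maximum point of $t$ on $\partial B$, shows that $|z|<c_1/\kappa$ in the box. So the boundary of $M$ is given there by \eqref{bdata}. By \eqref{dist} this function is $O(h(\lambda(|X_0|)))$ in the box. The same is true of its derivatives, because it belongs to a fixed finite-dimensional space.

Let us translate and dilate so that $z_0=0$ and $r_0=1$. As $\varepsilon_0\to0$, the minimizing currents $M$ converge to $\CC$ with multiplicity one, and their boundaries, if present, converge smoothly. By Allard's interior and boundary regularity theorems \cite{Al1,Al2}, for $\varepsilon_0$ small $M$ is the graph of a function $w$ with small $C^{1,\alpha}$ norm in a smaller box. Now \eqref{estw} follows from \eqref{dist}, \eqref{hprop} and Schauder estimates. The statement on the sign follows from (i).

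(iii) It suffices to apply \eqref{estw} to \eqref{bdata} at $z=0$ and at $z=1$.
\end{proof}

\section{Balanced solutions and their linearization}

If $\|M\|_{\rho,\rho}\le\varepsilon_0$, then $w$ is defined at the points $(\rho\omega,0)$, and we can set
$$F_\kappa(a,\rho):=\Big(\int_\Sigma w(\rho\omega,0)\,\phi_j(\omega)\,d\omega\Big)_{j\in J}\in\R^J .$$

\begin{definition}
We say that $(\kappa,a,\rho)$ is \emph{balanced} if $\|M_{\kappa,a}\|_{\rho,\rho}\le\varepsilon_0$ and $F_\kappa(a,\rho)=0$.
\end{definition}

The next result is the main step of the paper. It shows that a balanced solution is governed by the Jacobi field $zr^{-\gamma}\phi_1$ at every scale between $\rho$ and $1$.

\begin{proposition}\label{prop:lin}
Let $(\kappa_i,a_i,\rho_i)$ be balanced, let $M_i:=M_{\kappa_i,a_i}$, and assume that $\|M_i\|_{\rho_i,\rho_i}\to0$. Let $\rho_i\le R_i\le1$ and $\epsilon_i:=\|M_i\|_{\rho_i,R_i}$. Then, up to a subsequence, there is $A>0$ such that
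$$\frac{w_i(R_iX)}{R_i\,h(\epsilon_i)}\to A\,z\,r^{-\gamma}\phi_1$$
uniformly on compact subsets of $\CC\cap\{r\le1\}$.
\end{proposition}

\begin{proof}
Set $\lambda_i:=\epsilon_iW_{\rho_i,R_i}$. By \eqref{compare} we have $\epsilon_i\to0$ and $\lambda_i(2)\to0$. We pass to subsequences without further notice, and we divide the proof into five steps.

\medskip\noindent\textbf{Step 1:} Blow-up at a given scale.

Let $s_i\in[\rho_i,1]$ be such that $e_i:=\lambda_i(s_i)/s_i\to0$. Let $\ell:=\lim1/s_i\in[1,\infty]$, and let $\widehat W$ be the limit of $\lambda_i(s_i\,\cdot)/\lambda_i(s_i)$. Then $\widehat W(s)\le\max\{1,s\}^{q_+}$. By \eqref{estw}, \eqref{hprop} and \eqref{eqw}, the functions $w_i(s_iX)/(s_ih(e_i))$ converge on $\CC\cap\{r<\ell\}$, locally in $C^2$, to a solution $v$ of $\LL v=0$ with
\begin{equation}\label{boundv}
|v|\lesssim r^{-\gamma}\,\widehat W(|X|)^{1+\gamma}.
\end{equation}
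If $\ell<\infty$, the convergence holds up to the boundary. In that case, by Proposition \ref{prop:graph}(iii), the boundary values of $v$ are as in Proposition \ref{prop:jacobi}. Hence $v$ has the form \eqref{expansion}.

\medskip\noindent\textbf{Step 2:} $c_j=0$ for every $j\in J$.

If $\rho_i/s_i$ has a positive limit, this follows from $F_{\kappa_i}(a_i,\rho_i)=0$. If $\rho_i/s_i\to0$, then $\widehat W(s)\le s^{q_-}$ for $s\le1$. Thus \eqref{boundv} gives $|v_j(r,0)|\lesssim r^{d_--\gamma}$ near $r=0$, whereas $\gamma_j^+<d_--\gamma$ by \eqref{choiceq}.

\medskip\noindent\textbf{Step 3:} If $s_i/R_i\to\infty$ or $s_i/R_i\to0$, then $v=0$.

By Step 2, $v$ is homogeneous of degree $1-\gamma$. In the first case $\widehat W(s)=s^{q_+}$, and we let $X\to0$ along rays in \eqref{boundv}, recalling that $d_+>1$. In the second case $\ell=\infty$ and $\widehat W(s)=s^{q_-}$ for $s\ge1$. Then we let $X\to\infty$ along rays, recalling that $d_-<1$.

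\medskip\noindent\textbf{Step 4:} If $s_i=R_i$, then $c_j=0$ for every $j\in J_0$.

Here $e_i=\epsilon_i$. We dilate by $1/R_i$, we drop the index $i$, and we write $\langle X\rangle:=(1+r^2+z^2)^{1/2}$. After the dilation $\lambda(|X|)\le\epsilon\langle X\rangle^{q_+}$. So $w$ is defined over the compact planar region
$$\mathcal D:=\{(r,z):\ \epsilon\langle X\rangle^{q_+}\le\varepsilon_0r,\ \ r\le1/R\}.$$
Set $\beta:=\gamma+\frac12$ and $b:=(1+\beta)q_+$. Since $h(s)^2\lesssim s^{1+\beta}$ for $s\le1$, from \eqref{eqw} and \eqref{estw} we get
$$|\LL_jw_j|\lesssim\epsilon^{1+\beta}\,r^{-\beta-2}\langle X\rangle^b\quad\text{in }\mathcal D .$$
On the part of $\partial\mathcal D$ where $\epsilon\langle X\rangle^{q_+}=\varepsilon_0r$ we have $|w_j|\lesssim r\simeq\epsilon^{1+\beta}r^{-\beta}\langle X\rangle^b$. On the part where $r=1/R$ we have $w_j=0$, because $j\notin J$.

We now construct a barrier. For $j\in J_0$ we have $\gamma_j^+=1-\gamma$ and $\gamma_j^-=1+\gamma-k$. Since $2\gamma\le k-2$, and $b<3/2$ by \eqref{choiceq}, it follows that
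$$\gamma_j^-<-\beta<b-\beta<\gamma_j^+ .$$
Therefore $P_j(-\beta)<0$ and $P_j(b-\beta)<0$. A direct computation gives
$$\LL_j\big(r^{-\beta}\langle X\rangle^b\big)=\Big(\frac{P_j(-\beta)}{r^2}+O\big(\langle X\rangle^{-2}\big)\Big)r^{-\beta}\langle X\rangle^b,\qquad\LL_j\,r^{b-\beta}=P_j(b-\beta)\,r^{b-\beta-2}.$$
The first expression is negative where $r/\langle X\rangle$ is small. In the remaining region $r\simeq\langle X\rangle$, and it is dominated by a multiple of the second one. Hence, for $K$ large, the positive function $\psi:=r^{-\beta}\langle X\rangle^b+Kr^{b-\beta}$ satisfies
$$-\LL_j\psi\gtrsim r^{-\beta-2}\langle X\rangle^b .$$
The maximum principle, applied to $\pm w_j/\psi$, gives $|w_j|\lesssim\epsilon^{1+\beta}\psi$ in $\mathcal D$. As $\epsilon^{1+\beta}=o(h(\epsilon))$, we conclude that $c_j=0$.

\medskip\noindent\textbf{Step 5:} The limit at the scale $R_i$ is not zero.

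Let $X_i=(x_i,z_i)\in M_i$ be a point where $\|M_i\|_{\rho_i,R_i}$ is attained, and set $\bar s_i:=\max\{\rho_i,|X_i|\}$. Then $|t(x_i)|=\lambda_i(\bar s_i)$.

We first observe that $\bar s_i$ is bounded. Indeed, by Propositions \ref{prop:global} and \ref{prop:graph}(iii) we have $|t|\lesssim\lambda_i(1)(1+|z|)^{q_0}$ on $M_i$. On the other hand $\lambda_i(\bar s_i)=\lambda_i(1)\bar s_i^{\,q_+}$ if $\bar s_i\ge1$, and $q_+>q_0$.

Set $s_i:=\min\{\bar s_i,1\}$. We have $\lambda_i(s_i)\le|t(x_i)|\le\|M_i\|_{\rho_i,\rho_i}\bar s_i$, so $e_i\to0$ and Step 1 applies. On $M_i\cap\{r\le s_i,\ |z-z_i|\le s_i\}$ we have $|t|\le\lambda_i(3\bar s_i)\le3|t(x_i)|$. We claim that there is $X_i'=(x_i',z_i')\in M_i$ with
$$|x_i'|\ge c_0s_i,\qquad|X_i'|\le3\bar s_i,\qquad|t(x_i')|\ge\lambda_i(s_i)/3 .$$
If $|x_i|\ge c_0s_i$ we take $X_i'=X_i$. Otherwise we use Proposition \ref{prop:tube} with $T=s_i$ and $r_0=c_0s_i$.

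The points $X_i'/s_i$ stay in a compact set disjoint from the axis $\{r=0\}$. By \eqref{dist} and \eqref{hprop}, at the corresponding points of $\CC$ the ratio $|w_i|/(s_ih(e_i))$ is bounded away from zero. Thus the limit at the scale $s_i$ is not zero. By Step 3, the ratio $s_i/R_i$ has a finite positive limit. Then the limits at the scales $s_i$ and $R_i$ differ only by a dilation and a positive factor, and so the latter is not zero either.

By Steps 2 and 4 this limit equals $Azr^{-\gamma}\phi_1$. Since $w_i$ is increasing in $z$, we have $A>0$.
\end{proof}

Arguing by contradiction, we obtain at once a uniform statement.

\begin{corollary}\label{cor:lin}
There exist $\delta\in(0,\varepsilon_0/2]$ and $c_2>0$ with the following property. If $(\kappa,a,\rho)$ is balanced and $\|M\|_{\rho,\rho}\le\delta$, then
$$\pm w(R\omega,\pm R)\ge c_2\,R\,h\big(\|M\|_{\rho,R}\big)\qquad\forall\omega\in\Sigma,\ \forall R\in[\rho,1].$$
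\end{corollary}

\section{Existence of the entire solution}

We fix $\delta$ as in Corollary \ref{cor:lin}. By Proposition \ref{prop:graph}(iii), after reducing $\delta$ we may assume that $\|M_{\kappa,a}\|_{\rho,\rho}\le\delta$ implies $|a|<a_0$.

\begin{proposition}\label{prop:degree}
For every sufficiently small $\kappa>0$ there is a balanced triple $(\kappa,a_\kappa,\rho_\kappa)$ with $\|M_{\kappa,a_\kappa}\|_{\rho_\kappa,\rho_\kappa}=\delta$. Moreover $\rho_\kappa\to0$ as $\kappa\to0$.
\end{proposition}

\begin{proof}
Fix $\kappa$. The function $\mathcal N(a,\rho):=\|M_{\kappa,a}\|_{\rho,\rho}$ is continuous for $|a|\le a_0$ and $0<\rho\le1$. Since $M_{\kappa,a}$ projects onto $\overline B$ and lies in $\{|z|\le c_1/\kappa\}$, we have
$$\mathcal N(a,\rho)\gtrsim\rho^{q_+-1}(1+c_1/\kappa)^{-q_+}.$$
Hence $\{\mathcal N\le\delta\}$ is a compact subset of $\{|a|<a_0\}\times(0,1]$. The map $F_\kappa$ is continuous on this set, because $w(\rho\omega,0)$ is the unique zero of $\sigma\mapsto u_{\kappa,a}(\Xi(\rho\omega,\sigma))$.

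Let $\mathcal O_\rho:=\{a:\mathcal N(a,\rho)<\delta\}$. By \eqref{bdata} we have $F_\kappa(a,1)=a$. By Proposition \ref{prop:global}, $0\in\mathcal O_1$ if $\kappa$ is small. Thus $\deg(F_\kappa(\cdot,1),\mathcal O_1,0)=1$, while $\mathcal O_\rho$ is empty for small $\rho$. If $F_\kappa$ had no zero on $\{\mathcal N=\delta\}$, then $\deg(F_\kappa(\cdot,\rho),\mathcal O_\rho,0)$ would not depend on $\rho$, by the homotopy invariance of the degree on variable domains (see \cite{De}). This contradiction proves the first assertion.

For the second one, we use \eqref{bdata}, Corollary \ref{cor:lin} with $R=1$, and \eqref{compare}:
$$2\kappa\phi_1(\omega)=w(\omega,1)-w(\omega,-1)\ge2c_2\,h\big(\delta\rho_\kappa^{1-q_-}\big).$$
Hence $\rho_\kappa\to0$ as $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:asymp}]
With the notation of Proposition \ref{prop:degree}, the functions
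$$U_\kappa(x):=\rho_\kappa^{-1}u_{\kappa,a_\kappa}(\rho_\kappa x)$$
solve \eqref{mse} on balls which exhaust $\R^n$ as $\kappa\to0$. We proceed in three steps.

\medskip\noindent\textbf{Step 1:} Uniform bounds.

Proposition \ref{prop:graph}(i) with $R=\rho_\kappa$ gives
\begin{equation}\label{lower}
\pm t(x)>\delta\max\{1,|(x,z)|\}^{q_+}\quad\Longrightarrow\quad\pm U_\kappa(x)>|z| .
\end{equation}

Next let $R\in[\rho_\kappa,1]$. By Corollary \ref{cor:lin}, \eqref{dist}, \eqref{hprop} and \eqref{compare}, on $M_{\kappa,a_\kappa}\cap\{r=R,\ z=R\}$ we have
$$t\gtrsim R\,\|M_{\kappa,a_\kappa}\|_{\rho_\kappa,R}\ge\delta\rho_\kappa(R/\rho_\kappa)^{q_-}.$$
By Proposition \ref{prop:graph}(i)--(ii) and the monotonicity of $t$ along the arcs, the same lower bound for $t$ holds on the set $\{x:|x|=R,\ u_{\kappa,a_\kappa}(x)\ge R\}$. We can argue in the same way at the height $z=-R$. Hence there is $c>0$, independent of $\kappa$, such that for $1\le|x|\le1/\rho_\kappa$
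\begin{equation}\label{upper}
\pm t(x)<2c|x|^{q_-}\quad\Longrightarrow\quad\pm U_\kappa(x)\le|x| .
\end{equation}

\medskip\noindent\textbf{Step 2:} The limit is finite.

By Theorem \ref{thm:Mir}, along a sequence $\kappa\to0$ the functions $U_\kappa$ converge a.e.\ to some $u\colon\R^n\to[-\infty,+\infty]$. Assume by contradiction that $P:=\{u=+\infty\}$ is not negligible, and let $\overline P$ be the support of its characteristic function. By \eqref{upper} we have $t\ge2c|x|^{q_-}$ on $\overline P\setminus\overline B$. So $t$ attains its minimum $t_0$ on $\overline P$.

The function $t$ has no local minimum in $\R^n$, hence $t_0$ is attained on $\partial P$. The sets $P\subset\{t>t_0\}$ minimize perimeter and their boundaries touch. By Theorem \ref{thm:SMP} they coincide. This is impossible, because $\{t=t_0\}$ is unbounded while $t\to+\infty$ at infinity on $\overline P$.

In the same way $\{u=-\infty\}$ is negligible. By Theorem \ref{thm:Mir}, $u$ is a smooth entire solution of \eqref{mse}.

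\medskip\noindent\textbf{Step 3:} Behaviour at infinity.

Since $u$ is continuous, \eqref{lower} and \eqref{upper} hold for $u$, with a weak inequality in the conclusion of \eqref{lower}. Then \eqref{upper} gives Theorem \ref{thm:asymp}(ii). If Theorem \ref{thm:asymp}(i) failed at some $x$, we could apply \eqref{lower} with $z$ slightly larger than $|u(x)|$, which is absurd.

Finally let $x\notin C$ and $z>0$. Since $t$ is $1$-homogeneous and $q_+<1$, for all large $\theta$ we have $|t(\theta x)|>\delta\max\{1,\theta|(x,z)|\}^{q_+}$. By \eqref{lower}, $u(\theta x)\ge\theta z$ if $x\in E$, and $u(\theta x)\le-\theta z$ otherwise. As $z$ is arbitrary, \eqref{blowdown} follows. Thus the blow-downs of the subgraph of $u$ converge to $E\times\R$, and the proof is complete.
\end{proof}

\end{document}
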